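\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\hnp}{\mathcal{H}^{(k)}(n,p)}

\title{The Erd\H{o}s matching conjecture in large hypergraphs and in random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $k$, the Erd\H{o}s matching conjecture holds for all $k$-uniform hypergraphs with sufficiently many vertices, whatever the size of the matching. The main step is a sharp bound on the upper tail of a sum of independent, identically distributed, nonnegative random variables, which was conjectured by \L{}uczak, Mieczkowska, and \v{S}ileikis. We also obtain an analog of the matching theorem for random hypergraphs of growing average degree.
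\end{abstract}

\section{Introduction}

In 1959, Erd\H{o}s and Gallai~\cite{EG} determined how many edges a graph on $n$ vertices can have without containing $s+1$ disjoint edges. For $k$-uniform hypergraphs there are two natural candidates for the extremal example: the \emph{clique}, which consists of all $k$-subsets of a set of $k(s+1)-1$ vertices, and the \emph{cover}, which consists of all $k$-sets meeting a set of $s$ vertices. Write $\nu(G)$ for the size of a largest matching in $G$. In 1965, Erd\H{o}s~\cite{E} conjectured that every $k$-uniform hypergraph $G$ on $n\geq k(s+1)-1$ vertices with $\nu(G)\leq s$ satisfies
\begin{equation}\label{eq:emc}
e(G)\leq \max\left\{\binom{k(s+1)-1}{k},\ \binom nk-\binom{n-s}{k}\right\}.
\end{equation}
If $s/n\to x\in[0,1/k]$, then the right side is $(f_k(x)+o(1))\binom nk$, where
\[
f_k(x)=\max\left\{(kx)^k,\ 1-(1-x)^k\right\}.
\]

Here we prove \eqref{eq:emc} for every $k$ and all but finitely many pairs $(n,s)$. We then carry the result over to sparse random hypergraphs.

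\subsection{Large matchings}

The case $k=3$ was settled by \L{}uczak and Mieczkowska~\cite{LM} for large $n$ and by Frankl~\cite{F3} for all $n$. For general $k$, Erd\H{o}s proved \eqref{eq:emc} when $n$ is large in terms of both $k$ and $s$. His range was extended by Bollob\'as, Daykin, and Erd\H{o}s~\cite{BDE}, by Huang, Loh, and Sudakov~\cite{HLS}, and by Frankl, whose result we will use.

\begin{theorem}[Frankl~\cite{F13}]\label{thm:frankl}
If $G$ is a $k$-uniform hypergraph on $n\geq(2s+1)k-s$ vertices and $\nu(G)\leq s$, then $e(G)\leq\binom nk-\binom{n-s}k$.
\end{theorem}

Frankl and Kupavskii~\cite{FK} reached $n\geq\frac53sk-\frac23s$ for large $s$. The recent solution of Feige's conjecture, discussed below, gives the asymptotic form of \eqref{eq:emc} for $n\geq(k+1)s$. At the other end, Kolupaev and Kupavskii~\cite{KK}, improving on Frankl~\cite{F17}, proved \eqref{eq:emc} for $k\geq5$, large $s$, and $n<(k+\frac1{100k})(s+1)$.

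The clique and the cover change places at $n\approx(k+\delta_k)s$, where $\delta_k\to\log\frac e{e-1}=0.458\ldots$ as $k\to\infty$. So for general $k$ these results miss both the transition and most of the range in which the clique should be extremal. Our main theorem places no restriction on the ratio $n/s$.

\begin{theorem}\label{thm:main}
For every $k\geq2$ there exists $n_0$ such that the following holds for all $n\geq n_0$ and all $s$ with $n\geq k(s+1)-1$. Every $k$-uniform hypergraph $G$ on $n$ vertices with $\nu(G)\leq s$ satisfies \eqref{eq:emc}.
\end{theorem}

\subsection{Sums of independent random variables}

Alon, Frankl, Huang, R\"odl, Ruci\'nski, and Sudakov~\cite{AFHRRS} showed that fractional matchings in hypergraphs are controlled by tail bounds for sums of nonnegative random variables. We deduce Theorem~\ref{thm:main} (Section~\ref{sec:dense}) from the following such bound (Section~\ref{sec:sums}). The inequality was conjectured by \L{}uczak, Mieczkowska, and \v{S}ileikis~\cite{LMS}. Its case $k=2$ goes back to Hoeffding and Shrikhande~\cite{HS}.

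\begin{theorem}\label{thm:tail}
Let $k\geq2$ and $0<x\leq1/k$. If $X_1,\dots,X_k$ are independent copies of a random variable $X$ with values in $[0,1]$ and $\E X\leq x$, then
\[
\Pr(X_1+\dots+X_k\geq1)\leq f_k(x).
\]
If equality holds, then $\E X=x$ and $X$ is supported on $\{0,1\}$ or on $\{0,1/k\}$.
\end{theorem}
\noindent
(The inequality extends to every nonnegative $X$, since we may replace $X$ by $\min\{X,1\}$.)

The closest earlier work concerns summands that need not have the same distribution. In 2026, Vlassis and Thomas~\cite{VT} proved a conjecture of Gaffke, and this led to a proof of Feige's conjecture. See Milojevi\'c and Sudakov~\cite{MS} for a short proof and for the connection with matchings. The sharp form of Feige's inequality gives the bound in Theorem~\ref{thm:tail} for $x\leq1/(k+1)$. We understand that proofs have also been announced of Samuels' more general conjecture, and of \eqref{eq:emc} for large $s$ when $k=4$ or $n\geq(k+1)s$. We use none of these results.

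No inequality for arbitrary independent summands can cover the range of the clique. Indeed, let $X_2=\dots=X_k=x$, and let $X_1\in\{0,1-(k-1)x\}$ have mean $x$. The sum reaches $1$ with probability $x/(1-(k-1)x)$, which exceeds $(kx)^k$ whenever $0<x<1/k$.

\subsection{Random hypergraphs}

Let $\hnp$ denote the hypergraph on $[n]$ obtained by keeping each $k$-set independently with probability $p$. Bennett, DeBiasio, Dudek, and English~\cite{BDDE} found large monochromatic components and loose cycles in $\hnp$ as soon as $pn^{k-1}\to\infty$. They pass to a cluster hypergraph, solve a dense problem there, and expand each edge of the solution into a structure that nearly fills its clusters. For components, they solve the dense problem by moving to the link of a well-chosen vertex, which lowers the uniformity.

We follow their passage to clusters in Section~\ref{sec:random}. Theorem~\ref{thm:tail} is also proved by moving to a link, that of a vertex of weight zero. The main ingredient is a stronger inequality (Theorem~\ref{thm:strong}) whose failure would be inherited by that link. For random hypergraphs we get the following.

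\begin{theorem}\label{thm:random}
Let $k\geq2$ and $\alpha>0$, and suppose that $pn^{k-1}\to\infty$. Then a.a.s.\ the following holds for all integers $0\leq s\leq n/k$. The largest number of edges in a subgraph $G$ of $\hnp$ with $\nu(G)\leq s$ differs from $f_k(s/n)\,p\binom nk$ by at most $\alpha p\binom nk$.
\end{theorem}

\section{Notation and definitions}

The uniformity $k$ is fixed in all asymptotic statements, and \emph{a.a.s.} means with probability tending to $1$ as $n\to\infty$. We write $z_+=\max\{z,0\}$, and we set $f_k(x)=1$ for $x>1/k$.

A \emph{fractional matching} of $G$ gives nonnegative weights to the edges so that the edges at each vertex have total weight at most $1$. A \emph{fractional cover} is a function $w:V(G)\to[0,1]$ with $\sum_{v\in e}w(v)\geq1$ for every edge $e$. By linear programming duality, the largest total weight of a fractional matching equals the smallest total weight of a fractional cover. We denote this number by $\nu^*(G)$.

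A hypergraph on $[n]$ is \emph{shifted} if replacing a vertex of an edge $e$ by a smaller vertex outside $e$ always gives an edge. Every $k$-uniform hypergraph on $[n]$ can be turned into a shifted one with the same number of edges and no larger matching number (see~\cite{F87}).

\section{Random hypergraphs}\label{sec:random}

In this section we derive Theorem~\ref{thm:random} from Theorem~\ref{thm:main}.

\subsection{Sparse regularity}

For disjoint vertex sets $U_1,\dots,U_k$, let $d_p(U_1,\dots,U_k)$ be the number of edges with one vertex in each $U_i$, divided by $p|U_1|\cdots|U_k|$. The tuple is \emph{$(\ep,p)$-regular} if $d_p$ changes by at most $\ep$ whenever each $U_i$ is replaced by a subset of size at least $\ep|U_i|$. A hypergraph on $n$ vertices is \emph{$(\eta,p)$-upper uniform} if $d_p(U_1,\dots,U_k)\leq2$ whenever all $|U_i|\geq\eta n$. We need the weak hypergraph form of the sparse regularity lemma of Kohayakawa and R\"odl (see \cite[Theorem~3.1]{BDDE} and \cite[Lemma~4.2]{FKw}).

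\begin{theorem}\label{thm:reg}
For all $k\geq 2$, $\ep>0$, and $t_0$ there exist $\eta>0$ and $T_0$ such that, for all $0<p\leq1$, every sufficiently large $(\eta,p)$-upper uniform $k$-uniform hypergraph has an equipartition into $t$ clusters, $t_0\leq t\leq T_0$, in which all but $\ep\binom tk$ of the $k$-sets of clusters are $(\ep,p)$-regular.
\end{theorem}

\subsection{Large matchings}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Choose $0<\ep<\alpha/10$ so that $f_k(x+\ep)\leq f_k(x)+\alpha/2$ for all $x\geq0$. By Theorem~\ref{thm:main}, there exists $t_0\geq k^2/\ep$ such that every $k$-uniform hypergraph $R$ on $t\geq t_0$ vertices has
\begin{equation}\label{eq:cluster}
e(R)\leq\big(f_k(\nu(R)/t)+\ep\big)\binom tk.
\end{equation}
Let $\eta$ and $T_0$ be given by Theorem~\ref{thm:reg}, and let $H=\hnp$.

Call a family $\mathcal F$ of $k$-sets \emph{simple} if, for some partition of $[n]$ into at most $T_0$ parts, membership in $\mathcal F$ depends only on the sizes of the intersections with the parts. There are $e^{O(n)}$ simple families, and $pn^k/n\to\infty$. So by the Chernoff bound and the union bound, a.a.s.\ every simple family $\mathcal F$ contains $p|\mathcal F|+o(pn^k)$ edges of $H$. Assume that this holds. Then every subgraph of $H$ is $(\eta,p)$-upper uniform. The lower bound in the theorem also follows, by taking the edges inside $[ks]$ or the edges meeting $[s]$.

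Now let $G\subseteq H$ with $\nu(G)\leq s$, and apply Theorem~\ref{thm:reg} to $G$. We ignore rounding in the cluster size $n/t$. Let $R$ be the hypergraph on the clusters whose edges are the regular $k$-sets with $d_p>\ep$. By regularity, a maximal matching across such a $k$-set covers at least $(1-\ep)n/t$ vertices of each of its clusters. Hence $s\geq\nu(R)(1-\ep)n/t$, and so $\nu(R)/t\leq s/n+\ep$.

At most $\ep p\binom nk$ edges of $G$ go across regular $k$-sets with $d_p\leq\ep$. Every other edge has two vertices in one cluster, goes across an irregular $k$-set, or goes across an edge of $R$. The $k$-sets of these three kinds form a simple family, of size at most $(f_k(s/n+\ep)+3\ep)\binom nk$ by \eqref{eq:cluster}. Therefore
\[
e(G)\leq\big(f_k(s/n+\ep)+5\ep\big)p\binom nk\leq\big(f_k(s/n)+\alpha\big)p\binom nk.\qedhere
\]
\end{proof}

\section{$k$-uniform hypergraphs without $s+1$ disjoint edges}\label{sec:dense}

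Here we derive Theorem~\ref{thm:main} from Theorem~\ref{thm:tail}. Viewing a fractional cover as a random variable is the idea of~\cite{AFHRRS}. The step from approximate to exact structure was carried out for all $k$ by \L{}uczak and Mieczkowska~\cite{LM}. We include short proofs of the versions we need.

\begin{lemma}\label{lem:weights}
If $G$ is a shifted $k$-uniform hypergraph on $[n]$, then $\nu^*(G)\leq\nu(G)+2\lceil\sqrt n\,\rceil$.
\end{lemma}

\begin{proof}
Put $L=\lceil\sqrt n\,\rceil$. Cut $[n]$ into consecutive clusters $V_1,\dots,V_t$ of size $L$, the last one possibly smaller, so that $t\leq L$. The \emph{type} of a $k$-set is the list of the sizes of its intersections with the clusters. Call a type \emph{complete} if all $k$-sets of that type are edges and avoid $V_t$. If an edge avoids $V_1$, then subtracting $L$ from each of its vertices gives a set of complete type, because $G$ is shifted.

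Take an optimal fractional matching, discard the edges meeting $V_1$, and translate the others in this way. We obtain nonnegative weights on the complete types, with total at least $\nu^*(G)-L$, which put load at most $L$ on each of $V_1,\dots,V_{t-1}$. The total weight subject to these $t-1$ constraints is maximized at a basic solution, which has at most $t-1$ nonzero weights. Rounding them down loses less than $L$. The resulting integer weights can be realized by disjoint edges.
\end{proof}

In the next two lemmas, $G$ runs through a sequence of shifted $k$-uniform hypergraphs on $[n]$, where $n\to\infty$, $\nu(G)\leq s$, and $s/n\to x\in(0,1/k]$.

\begin{lemma}\label{lem:cover}
Suppose that $x<1/k$ and that there is a set $U$ of size $s+o(n)$ which meets only $o(n^k)$ non-edges. Then $e(G)\leq\binom nk-\binom{n-s}k$ for large $n$.
\end{lemma}

\begin{proof}
Put $m=n-k(s+1)$, which is of order $n$. All but $o(n)$ vertices of $U$ lie in fewer than $\binom m{k-1}$ non-edges. Choose a set $Y$ of $s-t$ such vertices, with $0\leq t=o(n)$.

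Suppose that $G-Y$ has a matching of size $t+1$. We extend it greedily by one edge for each vertex of $Y$, taking the other $k-1$ vertices outside $Y$. This is possible because at least $m$ vertices outside $Y$ are unused at every step. We get $s+1$ disjoint edges, a contradiction. Thus $\nu(G-Y)\leq t$, and Theorem~\ref{thm:frankl} gives $e(G-Y)\leq\binom{n-s+t}k-\binom{n-s}k$. At most $\binom nk-\binom{n-s+t}k$ edges meet $Y$, and the bound follows.
\end{proof}

\begin{lemma}\label{lem:clique}
Suppose that $(kx)^{k-1}>1/2$ and that there is a set $U$ of size $ks+o(n)$ which contains only $o(n^k)$ non-edges. Then $e(G)\leq\binom{k(s+1)-1}k$ for large $n$.
\end{lemma}

\begin{proof}
Put $M=k(s+1)-1$, and let $m\leq n$ be largest such that all $k$-subsets of $[m]$ are edges. Then $m\leq M$. As $G$ is shifted, no edge avoids $[m]$. So $|U\setminus[m]|=o(n)$, and hence $m=M-o(n)$.

Fix $0<\eta<x$ with $k!\,\eta<2(kx)^{k-1}-1$. Call a vertex \emph{heavy} if it lies in $[m]$ or has degree at least $\eta n^{k-1}$. The heavy vertices form an initial segment $[h]$. Let $I=[\lfloor\eta n/2\rfloor]$. A heavy vertex outside $[m]$ lies in an edge that avoids $I$, so it forms an edge with every $(k-1)$-subset of $I$.

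Let $\ell=\min\{h,M+1\}$ and $t=M-\ell$, so that $-1\leq t=o(n)$. Let $G'$ consist of the edges not contained in $[\ell]$. We claim that $G'$ has no matching of size $t+1$. Otherwise, extend such a matching by joining each uncovered vertex of $[\ell]\setminus[m]$ to $k-1$ unused vertices of $I$. This is possible since only $o(n)$ vertices are involved. Then add edges inside $[m]$ until fewer than $k$ of its vertices remain. The resulting matching covers at least $\ell-(k-1)+(t+1)=ks+1$ vertices, a contradiction. In particular $t\neq-1$, so $\ell=h\leq M$.

Let $Y$ be the set of vertices of degree at least $\eta n^{k-1}$ in $G'$. Then $Y\subseteq[h]$. Also $|Y|\leq t$, since otherwise we could greedily choose $t+1$ disjoint edges of $G'$. The edges of $G'-Y$ are covered by the at most $kt$ vertices of a maximal matching of $G'-Y$. Since $h=(kx+o(1))n$, the choice of $\eta$ gives
\[
e(G')\leq t\left(\binom{n-1}{k-1}-\binom{h-1}{k-1}+k\eta n^{k-1}\right)\leq t\binom h{k-1}\leq\binom Mk-\binom hk.
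\]
Thus $e(G)\leq\binom Mk$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there is a sequence of counterexamples $G$ with $n\to\infty$. We may assume that they are shifted and that $s/n\to x\leq1/k$. Theorem~\ref{thm:frankl} shows that $x>0$. We have $e(G)\geq(f_k(x)-o(1))\binom nk$.

By Lemma~\ref{lem:weights}, $G$ has a fractional cover $w$ of total weight at most $(x+o(1))n$. After passing to a subsequence, the weight of a uniformly random vertex converges in distribution to some $X\in[0,1]$ with $\E X\leq x$. The weights of $k$ independent random vertices sum to at least $1$ with probability at least $k!\,e(G)/n^k$. This event is closed, so $\Pr(X_1+\dots+X_k\geq1)\geq f_k(x)$. Hence equality holds in Theorem~\ref{thm:tail}, and there are two cases.

First suppose that $X\in\{0,1\}$. Then $f_k(x)=1-(1-x)^k<1$, so $x<1/k$. The set $U=\{v:w(v)\geq1/k\}$ has size $(x+o(1))n$ and meets every edge. By the lower bound on $e(G)$, it meets only $o(n^k)$ non-edges. Now Lemma~\ref{lem:cover} gives a contradiction.

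Next suppose that $X\in\{0,1/k\}$. Then
\[
f_k(x)=(kx)^k\geq1-(1-x)^k\geq kx-\binom k2x^2>\frac{kx}2,
\]
so $(kx)^{k-1}>1/2$. The set $U=\{v:w(v)>1/(2k)\}$ has size $(kx+o(1))n$. An edge not contained in $U$ has a vertex of weight at least $\frac{1-1/(2k)}{k-1}>\frac1k$, and there are only $o(n)$ such vertices. So all but $o(n^k)$ edges lie in $U$, and therefore $U$ contains only $o(n^k)$ non-edges. Now Lemma~\ref{lem:clique} gives a contradiction.
\end{proof}

\section{Sums of $k$ identically distributed variables}\label{sec:sums}

The argument in this section relies on two numerical lemmas, whose proofs are postponed to Section~\ref{sec:lemmas}.

\subsection{A stronger inequality}

Let $X$ be a bounded nonnegative random variable with mean $\mu$, and let $S_k$ be the sum of $k$ independent copies of $X$. Define
\[
P_k=\Pr(S_k\geq1),\qquad Q_k=1-P_k,\qquad A_k=\E(S_k-1)_+,\qquad B_k=\E(1-S_k)_+.
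\]
Then
\begin{equation}\label{eq:basic}
A_k-B_k=k\mu-1\qquad\text{and}\qquad B_k\leq Q_k.
\end{equation}
Let $k\geq2$, $0<Q<1$, and $P=1-Q$. The distribution on $\{0,1/k\}$ with $Q_k=Q$ has $(B_k,A_k)=(1-P^{1/k},0)$. The distribution on $\{0,1\}$ with $Q_k=Q$ has $(B_k,A_k)=(Q,\,k(1-Q^{1/k})-P)$. The line through these two points has slope
\[
\zeta_k(Q)=\frac{k(1-Q^{1/k})-P}{P^{1/k}-P},
\]
where the numerator and the denominator are both positive. We will show that no distribution with $Q_k=Q$ lies below this line.

Set $\zeta_k(1)=0$, which makes $\zeta_k$ continuous on $(0,1]$, and set $\zeta_1\equiv0$. For $k\geq1$ and $Q_k>0$, let
\[
V_k(X)=A_k-\zeta_k(Q_k)\big(B_k-1+P_k^{1/k}\big).
\]

\begin{theorem}\label{thm:strong}
Let $k\geq2$, and let $X$ be bounded and nonnegative with $Q_k>0$. Then
\begin{enumerate}
\item $V_k(X)\geq0$, and
\item if $V_k(X)=0$, then $A_k=0$ or $B_k=Q_k$.
\end{enumerate}
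\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
There is nothing to prove if $P_k=0$. If $P_k=1$, then $X\geq1/k$ almost surely, so $X=x=1/k$. Now assume that $0<P_k<1$, and put $u=Q_k^{1/k}$ and $v=P_k^{1/k}$. The function $f_k$ is strictly increasing on $[0,1/k]$ and takes the value $P_k$ at $\min\{v/k,1-u\}$. So it is enough to show that $\mu\geq\min\{v/k,1-u\}$, with equality only if $X$ is supported on $\{0,1/k\}$ or on $\{0,1\}$.

If $A_k=0$, then $X\leq1/k$ and $\Pr(X=1/k)=v$. Thus $\mu\geq v/k$, with equality only if $X\in\{0,1/k\}$. If $B_k=Q_k$, then almost surely $S_k=0$ whenever $S_k<1$. Thus $X\in\{0,1\}$ and $\mu=1-u$.

In the remaining case, $A_k>0$ and $V_k(X)>0$. Write $B_k=1-v+\tau(v-P_k)$, so that $\tau\leq1$. If $\tau\leq0$, then \eqref{eq:basic} gives $k\mu>v$. If $\tau>0$, then $A_k>\tau(k(1-u)-P_k)$, and \eqref{eq:basic} gives $\mu>\tau(1-u)+(1-\tau)v/k$.
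\end{proof}

\subsection{Passing to the link}

Fixing one summand at $0$ turns $S_k$ into $S_{k-1}$. In a weighted hypergraph, this amounts to taking the link of a vertex of weight zero. We now set up notation for comparing the two levels.

Let $k\geq2$ and $j=k-1$, and let $Q,Q'$ be real numbers with
\begin{equation}\label{eq:range}
0<Q<1\qquad\text{and}\qquad Q^{j/k}\leq Q'\leq1.
\end{equation}
Put
\begin{equation}\label{eq:def1}
\begin{gathered}
P=1-Q,\qquad u=Q^{1/k},\qquad v=P^{1/k},\qquad \zeta=\zeta_k(Q),\\
N=k(1-u)-P,\qquad W=v-P,\qquad Z=P+\zeta Q.
\end{gathered}
\end{equation}
Define $P',u',v',\zeta',N',W',Z'$ in the same way, with $(j,Q')$ in place of $(k,Q)$. Note that $N=\zeta W$ and $N'=\zeta'W'$, also when $j=1$ or $Q'=1$. Finally, let $y=u'/u\geq1$ and
\begin{equation}\label{eq:def2}
\begin{gathered}
g=\frac{uQ'}Q-1=y^j-1,\qquad h=\frac{vP'}{kP},\qquad \lambda=\frac{ju}{1+y+\dots+y^{j-1}},\\
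\Delta=(1-\lambda)h-\zeta'\left(h+\frac{jv}k-v'\right).
\end{gathered}
\end{equation}
Observe that $\lambda g=j(u'-u)$.

Suppose that $X$ has law $\pi$ and $0<Q_k<1$. For $z\geq0$, let $D(z)$ be the right derivative at $\theta=0$ of $V_k$ along the laws $(1-\theta)\pi+\theta\delta_z$, where $\delta_z$ is the point mass at $z$. Along these laws, $P_k$, $A_k$, and $B_k$ are polynomials in $\theta$. Their derivatives at $0$ are $k$ times
\begin{equation}\label{eq:derivs}
\Pr(S_j+z\geq1)-P_k,\qquad \E(S_j+z-1)_+-A_k,\qquad \E(1-S_j-z)_+-B_k.
\end{equation}
By the chain rule, $D(z)$ is a linear combination of these three functions, with coefficients that do not depend on $z$. Hence
\begin{equation}\label{eq:D}
D\text{ is right-continuous}\qquad\text{and}\qquad \int D\,d\pi=0.
\end{equation}

\begin{lemma}\label{lem:link}
Let $k\geq2$, and let $X$ be bounded and nonnegative with $0<Q_k<1$. Suppose that $V_k(X)\leq0\leq V_{k-1}(X)$ and $D(0)=0$. Then $V_k(X)=0$, and $A_k=0$ or $B_k=Q_k$.
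\end{lemma}

\begin{proof}
Write $Q,A,B$ for $Q_k,A_k,B_k$, and write $Q',A',B'$ for $Q_j,A_j,B_j$. If $S_k<1$, then each of the $k$ sums obtained by omitting one summand is less than $1$. So the Loomis--Whitney inequality for product measures (see~\cite{Fi}) gives $Q^{j}\leq(Q')^{k}$. Thus \eqref{eq:range} holds, and we may use the notation \eqref{eq:def1} and \eqref{eq:def2}.

Define $\tau$, $\ep$, and $\sigma$ by
\[
B=1-v+\tau W,\qquad A=\tau N-k\ep,\qquad B'=B+\mu Q'-\sigma.
\]
Then $V_k(X)=-k\ep$, so $\ep\geq0$. We have $\tau\geq0$ because $A\geq0$. We have $\tau\leq1$ because $B\leq Q$, and $\tau=1$ exactly when $B=Q$. Also $\sigma\geq0$, as we see by taking expectations in
\[
(1-S_j)_+-(1-S_j-X_k)_+\leq X_k\mathbf 1_{\{S_j<1\}}.
\]
From \eqref{eq:basic} we get
\begin{equation}\label{eq:mu}
\mu=\tau(1-u)+(1-\tau)\frac vk-\ep\qquad\text{and}\qquad A'=A-\mu P'-\sigma.
\end{equation}
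Put $\Gamma=\tau g-(1-\tau)h$. We will express both $D(0)$ and $V_j(X)$ in terms of $\Gamma$.

We begin with $D(0)$. Let $r=Q'-Q=P-P'$. As functions of $P$, the quantities $N$, $v$, and $W$ have derivatives $\frac uQ-1$, $\frac v{kP}$, and $\frac v{kP}-1$. So \eqref{eq:derivs} gives
\begin{align*}
\frac{D(0)}k&=(A'-A)-\zeta(B'-B)+r\left[\tau\left(\frac uQ-1\right)-\tau\zeta\left(\frac v{kP}-1\right)+\frac{\zeta v}{kP}\right]\\
&=-\mu(P'+\zeta Q')-(1-\zeta)\sigma+\tau r\left(\frac uQ-1+\zeta\right)+(1-\tau)\frac{r\zeta v}{kP}.
\end{align*}
Substitute \eqref{eq:mu} for $\mu$ and use $P'+\zeta Q'=Z-r(1-\zeta)$. The coefficient of $\tau$ becomes $Z(ru/Q-1+u)=Zg$, and the coefficient of $1-\tau$ becomes $Z\frac vk(r/P-1)=-Zh$. Since $D(0)=0$, we obtain
\begin{equation}\label{eq:stationary}
Z\Gamma=(1-\zeta)\sigma-(P'+\zeta Q')\ep.
\end{equation}

Next we compute $V_j(X)=A'-\zeta'(B'-1+v')$. The same substitutions give
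\[
V_j(X)=\tau G_1+(1-\tau)G_0-(k-Z')\ep-(1-\zeta')\sigma,
\]
where
\[
G_1=N-(1-u)Z'-\zeta'(v'-P)\qquad\text{and}\qquad G_0=-\frac vkZ'+\zeta'(v-v').
\]
Set $\chi=\lambda-(1-\zeta')Q$. We have
\[
(1-u)Q'+v'-P=W'-Qg\qquad\text{and}\qquad N-(1-u)P'-N'=j(u'-u)-Qg.
\]
Together with $\zeta'W'=N'$ and $j(u'-u)=\lambda g$, these show that $G_1=\chi g$. Similarly, $vP'/k=Ph$ gives $G_0=-Ph+\zeta'(Ph+jv/k-v')=-\chi h-\Delta$. Therefore
\[
V_j(X)=\chi\Gamma-(1-\tau)\Delta-(k-Z')\ep-(1-\zeta')\sigma.
\]
Now eliminate $\Gamma$ by \eqref{eq:stationary}. Using $Z+(1-\zeta)Q=1$, we arrive at the identity
\begin{equation}\label{eq:identity}
V_j(X)+(1-\tau)\Delta+\left(k-Z'+\frac{\chi(P'+\zeta Q')}Z\right)\ep+\frac{(1-\zeta')-\lambda(1-\zeta)}Z\,\sigma=0.
\end{equation}

By Lemma~\ref{lem:signs}, we have $\chi\geq0$, and the coefficients of $\ep$ and $\sigma$ in \eqref{eq:identity} are positive. By Lemma~\ref{lem:delta}, we have $\Delta\geq0$. So all four terms are nonnegative, and hence all are zero. In particular $\ep=\sigma=0$, which gives $V_k(X)=0$. If $Q'<1$, then $\Delta>0$ by Lemma~\ref{lem:delta}, so $\tau=1$ and $B=Q$. If $Q'=1$, then $A'=P'=0$, and \eqref{eq:mu} gives $A=0$.
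\end{proof}

\subsection{Finding a stationary distribution}

It remains to arrange that $D(0)=0$. The following observation lets us move the bottom of the support to $0$.

\begin{observation}\label{obs:shift}
Let $k\geq2$ and $0<Q_k<1$, and let $x_0$ be the least point of the support of $X$. Then $t=1-kx_0$ is positive, and $X^*=(X-x_0)/t$ satisfies $V_k(X)\geq tV_k(X^*)$. The inequality is strict if $x_0>0$.
\end{observation}

\begin{proof}
We have $t>0$ because $Q_k>0$. Passing from $X$ to $X^*$ preserves $Q_k$ and divides $A_k$ and $B_k$ by $t$. So $V_k(X)=tV_k(X^*)+(1-t)\zeta_k(Q_k)(1-P_k^{1/k})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
We use induction on $k$. Since $V_1=A_1\geq0$, we may assume that $V_{k-1}\geq0$ wherever it is defined. Both statements are clear when $Q_k=1$, for then $V_k=A_k=0$.

Suppose first that $V_k(X)<0$ for some finitely supported $X$. Choose such an $X$ whose support $T$ is as small as possible. By Observation~\ref{obs:shift}, we may assume that $0\in T$. Among the laws on $T$ with $Q_k>0$, take a sequence along which $V_k$ tends to its infimum and which converges to some law $\pi$. Let $\mu_\pi$ be the mean of $\pi$.

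We claim that $Q_k>0$ for $\pi$. Suppose not. Then the least atom $c$ of $\pi$ satisfies $1/k\leq c\leq\mu_\pi$. Along the sequence we have $Q_k\to0$ and $A_k\to k\mu_\pi-1$. Moreover $1-P_k^{1/k}\sim Q_k/k$ and $\zeta_k(Q_k)\sim k/Q_k$. Hence
\[
V_k=k\big(\mu_\pi-B_k/Q_k\big)+o(1).
\]
Consider a tuple in $T^k$ with sum less than $1-c$. It has an entry below $1/k$, and the mass of this entry tends to $0$. Replacing that entry by $c$, whose mass has a positive limit, gives a tuple with sum less than $1$. So the original tuple has probability $o(Q_k)$. It follows that $B_k\leq(c+o(1))Q_k$, and so $V_k\geq-o(1)$. This is impossible because the infimum is negative, and the claim is proved.

By continuity, $\pi$ attains the infimum. So it has $V_k<0$ and $0<Q_k<1$, and its support is all of $T$ by the choice of $T$. Since $\pi$ is a minimizer, $D(z)\geq0$ for all $z\in T$. Then \eqref{eq:D} forces $D(0)=0$, which contradicts Lemma~\ref{lem:link}. This proves the first statement for finitely supported $X$.

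For general $X$, the variables $2^{-m}\lceil2^mX\rceil$ are finitely supported and decrease to $X$ as $m\to\infty$. Their values of $Q_k$, $A_k$, and $B_k$ converge to those of $X$. So the first statement holds for $X$ as well.

Finally, suppose that $V_k(X)=0$ and $Q_k<1$, and let $\pi$ now be the law of $X$. By the first statement and Observation~\ref{obs:shift}, the point $0$ lies in the support of $\pi$. The first statement also gives $D(z)\geq0$ for all $z\geq0$. By \eqref{eq:D}, the function $D$ vanishes $\pi$-almost everywhere, so it has a zero in $[0,\eta)$ for every $\eta>0$. Right-continuity gives $D(0)=0$, and Lemma~\ref{lem:link} yields the second statement.
\end{proof}

\section{Technical lemmas}\label{sec:lemmas}

Throughout this section, $Q$ and $Q'$ are real numbers satisfying \eqref{eq:range}, and we use the notation \eqref{eq:def1} and \eqref{eq:def2}. Recall that $\zeta'=0$ if $j=1$ or $Q'=1$. We first rewrite $\zeta'$ in the remaining case.

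\begin{observation}\label{obs:ab}
Suppose that $j\geq2$ and $Q'<1$. Put
\[
a=\sum_{i=0}^{j-1}(u')^i,\qquad b=\sum_{i=0}^{j-1}(v')^i,\qquad \rho=\frac{j-a}{b-1},\qquad c=\sqrt{P'},\qquad d=\sqrt{Q'}.
\]
Then
\begin{enumerate}
\item $P'=(1-u')a$, \ $Q'=(1-v')b$, \ $W'=(1-v')(b-1)$, and $\zeta'=\rho\,\frac{1-u'}{1-v'}$;
\item $a\geq1+(j-1)d$, \ $b\geq1+(j-1)c$, and $0<\rho\leq\frac c{1+d}<1$.
\end{enumerate}
\end{observation}

\begin{proof}
The first part follows from the formula for a geometric sum, which also gives $N'=(1-u')(j-a)$. For the bounds on $a$ and $b$, apply the AM--GM inequality to the terms with $1\leq i\leq j-1$. These bounds give $\rho\leq(1-d)/c$, which equals $c/(1+d)$ since $c^2+d^2=1$.
\end{proof}

\begin{lemma}\label{lem:signs}
We have $Q\leq\lambda<1$, \ $Z'\leq k(1-u')<k$, and $1-\zeta'>\lambda(1-\zeta)$.
\end{lemma}

\begin{proof}
Since $1\leq y\leq1/u$, we have $Q\leq u^j\leq u/y^{j-1}\leq\lambda\leq u<1$.

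If $\zeta'=0$, then $Z'=1-(u')^j\leq j(1-u')$. Otherwise Observation~\ref{obs:ab} gives
\[
Z'=(1-u')(a+\rho b)=(1-u')(j+\rho)\leq k(1-u').
\]

For the last inequality, note that $W<Q$, so $Z>P+N=k(1-u)$. Thus
\[
Q(1-\zeta)=1-Z<ku-j\qquad\text{and}\qquad Q'(1-\zeta')=1-Z'\geq ku'-j.
\]
Also $\lambda Q'/Q=j/\Sigma$, where $\Sigma=y^{-1}+\dots+y^{-j}$. So it suffices to show that
\[
\Sigma\,(ku'-j)\geq j\,(ku'/y-j).
\]
For fixed $y\geq1$, both sides are affine in $u'$, so we need only check $u'=0$ and $u'=1$. At $u'=0$ the inequality says that $\Sigma\leq j$, which is clear. At $u'=1$ it holds because $\Sigma\geq jy^{-k}\geq j(k/y-j)$, by Bernoulli's inequality.
\end{proof}

\begin{lemma}\label{lem:delta}
We have $\Delta\geq0$, with strict inequality if $Q'<1$.
\end{lemma}

\begin{proof}
If $\zeta'=0$, then $\Delta=(1-\lambda)h$ and we are done. So assume that $j\geq2$ and $Q'<1$, and use the notation of Observation~\ref{obs:ab}. We have $h>0$ and
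\[
\frac\Delta h=1-\lambda-\zeta'R(Q),\qquad\text{where}\quad R(Q)=1+\frac{j(1-Q)-kv'(1-Q)^{j/k}}{P'}.
\]
Two applications of the AM--GM inequality give
\[
\lambda\leq u\,y^{-(j-1)/2}=\sqrt{u'\cdot\frac Q{Q'}}\leq\frac{u'}2+\frac Q{2Q'}.
\]
Fix $Q'$. By \eqref{eq:range} we have $Q\leq u'Q'$. So it is enough to prove that
\[
F(Q)=1-\frac{u'}2-\frac Q{2Q'}-\zeta'R(Q)
\]
is positive on $[0,u'Q']$. Since $R$ is convex, $F$ is concave, and we need only check the two endpoints.

At $Q=0$ we have
\[
R(0)=\frac{j(1-v')-W'}{P'}=\frac{(1-v')(j-(b-1))}{(1-u')a},
\qquad\text{so}\qquad F(0)=\frac{j(1-\rho)}a-\frac{u'}2.
\]
Let $\bar a=(a-1)/(j-1)$, so that $d\leq\bar a<1$. Since $(b-1)/(j-1)\geq c\geq c^2\geq1-\bar a^2$, we get $\rho\leq1/(1+\bar a)$, and hence $1-\rho>\bar a/2$. On the other hand, $u'a=u'+\dots+(u')^j\leq j\bar a$. Therefore $F(0)>0$.

Now let $Q=u'Q'$. Here $F(Q)=(1-u')\big(1-\rho R(Q)/(1-v')\big)$. By Observation~\ref{obs:ab}, it suffices to show that
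\begin{equation}\label{eq:endpoint}
\frac{R(Q)}{1-v'}<\frac{1+d}c.
\end{equation}
Put $z=(1-Q)/P'=1+Q'/a$. The inequality between the geometric and harmonic means gives
\[
R(Q)-(1-v')=v'+jz-k(v'z^j)^{1/k}\leq v'+jz-\frac{k^2v'z}{z+jv'}=\frac{j(z-v')^2}{z+jv'}.
\]
We have $1-v'=d^2/b$ and $z-v'=d^2(1/a+1/b)$. Also $z+jv'>1+jc$, since $j\geq2$ gives $v'\geq c$. Hence
\[
\frac{R(Q)}{1-v'}<1+\frac{jd^2}{1+jc}\left(\frac b{a^2}+\frac2a+\frac1b\right)\leq1+\frac1{1+jc}\left(\frac{jd}2+2d+\frac{d^2}c\right).
\]
In the last step we used $jc\leq b\leq j$, \ $a\geq jd$, and $a^2\geq4(j-1)d\geq2jd$. So \eqref{eq:endpoint} will follow from
\[
(1+d-c)(1+jc)-\frac{jcd}2-2cd-d^2\geq0.
\]
For fixed $c$ and $d$, the left side increases with $j$. At $j=2$ it equals $(1-c)(c+d)$, because $c^2+d^2=1$. This is nonnegative, as required.
\end{proof}

\section{Conclusion}

Theorem~\ref{thm:tail} holds for every $k$ and $x$, but Theorem~\ref{thm:main} falls short of the full conjecture of Erd\H{o}s: for each $k$ it leaves finitely many pairs $(n,s)$ undecided. Moreover, our proof uses compactness, so it gives no bound on $n_0$. The identity \eqref{eq:identity} keeps track of every loss in the induction, and it may lead to an explicit stability version of Theorem~\ref{thm:tail}, and so to an explicit $n_0$. Removing $n_0$ altogether seems to need another idea, since the error in Lemma~\ref{lem:weights} is not negligible when $s$ is small.

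\end{document}
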